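\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,mathrsfs,enumitem}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T^N}
\newcommand{\e}{\varepsilon}
\newcommand{\di}{\,\mathrm d}
\newcommand{\He}{\mathsf H}
\newcommand{\Ro}{\mathsf R}
\newcommand{\F}{\mathscr F}
\newcommand{\Ha}{\mathscr H^{N-1}}
\newcommand{\wto}{\overset{\star}{\rightharpoonup}}
\newcommand{\mres}{\mathbin{\llcorner}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Id}{Id}

\begin{document}

\title[Thresholding for heat content-type energies]{Unconditional convergence of thresholding for anisotropic and fractional heat content energies}
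\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Given $N\ge2$ and a symmetric stable semigroup of order $\alpha\in(1,2]$ with smooth positive spectral density, we prove that the associated multiphase thresholding scheme converges, up to subsequences, to an anisotropic Brakke flow which has quantized multiplicity and transports the phases. No convergence of the energies is assumed. The result covers the heat kernel, fractional heat kernels, and every anisotropy arising in the Bourgain--Brezis--Mironescu formula from a smooth positive density on the sphere. It follows from a theorem for general kernels satisfying a non-local atomic condition, which also gives the convergence of critical points to stationary varifolds.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Framework}
Let $N\ge2$, let $\T=\R^N/\mathbb Z^N$, and let $\mathcal V$ be a finite subset of a Euclidean space on which $\sigma(v,v')=|v-v'|^2$ satisfies the triangle inequality. A map $u\colon\T\to\mathcal V$ describes a partition into phases with surface tensions $\sigma$. By Schoenberg's theorem, this covers the conditionally negative semidefinite tensions of~\cite{EO}. Equal tensions correspond to the vertices of a regular simplex.

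Given an even probability density $K$ on $\R^N$ and $\e>0$, we set $K_\e=\e^{-N}K(\cdot/\e)$ and $\He_\e u=K_\e*u$, and we consider the heat content-type energy
\begin{equation}\label{eq:F}
\F_\e(u)=\int_{\T}e_\e(u)\di x,\qquad e_\e(u)(x)=\frac1\e\,\He_\e\big(|u-u(x)|^2\big)(x).
\end{equation}
For two phases, this is a Bourgain--Brezis--Mironescu (BBM) energy~\cite{BBM} with $p=1$. Gennaioli and Stefani~\cite{GS} characterized the kernels, radial or not, for which BBM energies have a local limit in the pointwise and $\Gamma$-sense, and treated the classical and fractional heat contents as applications. The limit of~\eqref{eq:F} is $\int\phi(\nu_u)\di\mu_u$, where
\[
\phi(\nu)=\int_{\R^N}|z\cdot\nu|\,K(z)\di z,\qquad \mu_u=\sigma(u^+,u^-)\,\Ha\mres J_u ,
\]
and $J_u$ is the jump set of $u\in BV(\T;\mathcal V)$, with normal $\nu_u$ and traces $u^\pm$.

$\Gamma$-convergence describes minimizers. However, a main use of~\eqref{eq:F} is through its gradient descent, the \emph{thresholding scheme} of Merriman, Bence and Osher~\cite{MBO} and Esedo\u glu and Otto~\cite{EO}. Starting from $u^0$, one lets
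\begin{equation}\label{eq:scheme}
u^n(x)\ \text{be a point of $\mathcal V$ nearest to}\ \He_\e u^{n-1}(x),\qquad x\in\T,\ n\ge1,
\end{equation}
with ties broken in any Borel way. We set $u_\e(t)=u^n$ for $t\in[n\e^2,(n+1)\e^2)$. The question is whether $u_\e$ converges to the gradient flow of the limit energy, that is, to multiphase anisotropic mean curvature flow.

\subsection{Convergence to a Brakke flow}
For two phases, the comparison principle gives convergence to the viscosity solution~\cite{Ev,BG,IPS,CSo}. For more phases and the Gaussian kernel, Laux and Otto~\cite{LO16,LO20} proved convergence to $BV$ and Brakke solutions \emph{assuming} that the time-integrated energies converge to those of the limit partition; see also~\cite{LL}. That assumption was verified for two phases and mean convex data in~\cite{FL}.

Unconditional convergence to isotropic Brakke flows is known for other approximations. These include the scalar Allen--Cahn equation~\cite{Il,To}, the scheme of~\cite{ST}, and, very recently, a vectorial Allen--Cahn system~\cite{LT} and two-phase flat flows~\cite{DS}. In the anisotropic case, elliptic regularization is studied in~\cite{ADMS} under a non-fattening assumption.

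Our main result needs no assumption on the evolution. It holds in every dimension, for any number of phases, and for kernels which may be non-radial and have heavy tails. With $\hat K(\xi)=\int e^{-i\xi\cdot z}K(z)\di z$, we require the following.
\begin{enumerate}[label=(K\arabic*),itemsep=.5ex]
\item\label{K1} $K\in C^3(\R^N)$ is an even, strictly positive probability density, and there is $\gamma\in(0,1)$ such that $|\nabla^jK(z)|\le C(1+|z|)^{-N-1-\gamma-j}$ for $0\le j\le3$.
\item\label{K2} $\hat K=\varrho^2$ with $\varrho\ge0$, and $\varrho(\xi)$ and $\xi\varrho(\xi)$ are bounded and Lipschitz.
\end{enumerate}
To state the last condition, we call \emph{gauge} any subadditive function of the form
\begin{equation}\label{eq:gauge}
d(z)=c+\int_{\R^N\setminus\{0\}}(1-\cos(\xi\cdot z))\di\mathfrak m(\xi),
\end{equation}
where $c\ge0$ and $\mathfrak m$ is a non-negative measure integrating $1\wedge|\xi|^2$. Gauges grow at most linearly, so we can define
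\[
\mathcal T(d)=\int_{\R^N}d(z)\big(2K(z)\Id+\nabla K(z)\otimes z\big)\di z .
\]
\begin{enumerate}[label=(K\arabic*),start=3]
\item\label{K3} If $d$ is a gauge and $\mathcal T(d)\nu=0$ for some $\nu\ne0$, then $d$ is a multiple of $z\mapsto|z\cdot\nu|$.
\end{enumerate}
This is a non-local counterpart of the atomic condition of~\cite{DDG}. An integration by parts gives
\begin{equation}\label{eq:Tflat}
\mathcal T(|z\cdot\nu|)=P(\nu),\qquad\text{where }P(\nu)=\phi(\nu)\Id-\nu\otimes\nabla\phi(\nu).
\end{equation}

Let $\Theta$ be the discrete set of finite sums of values of $\sigma$. A finite measure is \emph{quantized} if it equals $\theta\Ha\mres\Sigma$, with $\Sigma$ countably $(N-1)$-rectifiable and $\theta$ taking values in $\Theta$. We then write $\nu$ for a unit normal to $\Sigma$. For unit tensions, these measures are the integral varifolds. Finally, we set $\beta(\nu)=4\int_{\nu^\perp}K\di\Ha$.

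\begin{theorem}\label{th:main}
Assume \ref{K1}--\ref{K3} and let $u^0\in BV(\T;\mathcal V)$. Every sequence $\e\to0^+$ has a subsequence along which the following hold.
\begin{enumerate}[label=(\roman*),itemsep=.5ex]
\item\label{i} For every $t\ge0$, $u_\e(t)\to u(t)$ in $L^1$ and $e_\e(u_\e(t))\wto\omega_t$ as measures. Moreover, $u\in C^{0,1/2}([0,\infty);L^1)$ and $u(0)=u^0$.
\item\label{ii} For $t=0$ and for a.e.\ $t>0$, $\omega_t=\phi(\nu)\mu_t$ with $\mu_t$ quantized and $\mu_t\ge\mu_{u(t)}$. Moreover, $\mu_0=\mu_{u^0}$.
\item\label{iii} There is $V\in L^2(\mu_t\di t)$ such that, for a.e.\ $t>0$ and all $X\in C^1(\T;\R^N)$,
\[
\int P(\nu):\nabla X\di\mu_t=-\int\beta(\nu)\,V\,\nu\cdot X\di\mu_t .
\]
\item\label{iv} For every non-negative $\zeta\in C^\infty_c(\T\times[0,\infty))$,
\[
\int\zeta(\cdot,0)\di\omega_0+\int_0^\infty\!\!\int\Big(\phi(\nu)\,\partial_t\zeta+V\,\nabla\phi(\nu)\cdot\nabla\zeta-\beta(\nu)V^2\zeta\Big)\di\mu_t\di t\ge0 .
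\]
\item\label{v} For every $v\in\mathcal V$, the indicator $\chi$ of $\{u=v\}$ is locally $BV$ in space-time and satisfies $\partial_t\chi+V\nu\cdot D_x\chi=0$ in $\T\times(0,\infty)$.
\end{enumerate}
\end{theorem}

Property~\ref{iii} says that $\beta(\nu)V\nu$ is the anisotropic mean curvature vector, and it includes the balance of forces at junctions. Property~\ref{iv} is Brakke's inequality, and~\ref{v} prevents the phases from vanishing suddenly, as in~\cite{ST}. We do not claim that $\mu_t=\mu_{u(t)}$: interfaces may pile up, but only in whole sheets.

No monotonicity formula is available at this level of generality. Instead, we use the triangle inequality for $\sigma$ in three ways.

First, it implies that a phase holding a strict majority wins in~\eqref{eq:scheme}. We combine this with a contact set estimate in the spirit of~\cite{Sa,CSi} and an induction on scales, and obtain that the limit interfaces have finite area.

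Second, it implies that the limits of the difference quotients of $u_\e$ are gauges. Condition~\ref{K3} and the structure theorems of~\cite{DR,ADHR} then give rectifiability, and Allard's constancy lemma~\cite{Al} leads to quantization.

Third, when applied in space-time on the mesoscopic time scale of~\cite{LO16}, it shows that the force and the energy flux are determined by the same velocity. Brakke's inequality then follows from the local minimality of the scheme observed in~\cite{LO20}, through a one-step inequality of the same form as the one used for flat flows in~\cite{DS}.

\subsection{Heat-type kernels}
Given $\alpha\in(1,2]$ and an even, strictly positive $a\in C^\infty(\mathbb S^{N-1})$, we define the \emph{stable kernel} $K$ by
\begin{equation}\label{eq:stable}
\hat K=e^{-\varphi^\alpha},\qquad \varphi(\xi)^\alpha=\int_{\mathbb S^{N-1}}|\xi\cdot y|^\alpha\,a(y)\di\Ha(y).
\end{equation}
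The choice $\varphi(\xi)=|\xi|$ gives the heat kernel if $\alpha=2$, and the fractional heat kernel of order $s=\alpha/2$ otherwise.

\begin{theorem}\label{th:stable}
Every stable kernel satisfies \ref{K1}--\ref{K3}, with
\[
\phi=\frac2\pi\,\Gamma\Big(1-\frac1\alpha\Big)\varphi,\qquad \beta=\frac4\pi\,\Gamma\Big(1+\frac1\alpha\Big)\frac1\varphi\quad\text{on }\mathbb S^{N-1}.
\]
Moreover, for every even, strictly positive $b\in C^\infty(\mathbb S^{N-1})$ there is a stable kernel such that $\phi(\nu)=\int_{\mathbb S^{N-1}}|\nu\cdot y|\,b(y)\di\Ha(y)$.
\end{theorem}

The local limits found in~\cite{GS} for $p=1$ are of this last form, with a general measure in place of $b\Ha$, and non-negative kernels produce no other anisotropies; see also~\cite{EE}. Thus Theorem~\ref{th:main} applies to a dense set of the attainable anisotropies, with no closeness to the isotropic case. For the heat kernel, $\phi=\beta=2/\sqrt\pi$ on $\mathbb S^{N-1}$ and we obtain the usual Brakke flow.

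The proof of~\ref{K3} uses that the level sets of $\hat K$ are homothetic convex surfaces. This reduces the problem to one dimension, where Khinchine's representation of unimodal laws applies. Kernels whose Fourier transform is a function of a norm were used for thresholding in~\cite{BBC}.

\subsection{Critical points}
The same arguments give a counterpart for~\eqref{eq:F} of the theorem of Hutchinson and Tonegawa~\cite{HT}. No stability is required.

\begin{theorem}\label{th:static}
Assume \ref{K1}--\ref{K3}. Let $\e_k\to0^+$, and let $u_k$ be fixed points of~\eqref{eq:scheme} for $\e=\e_k$ with $\sup_k\F_{\e_k}(u_k)<\infty$. Up to a subsequence, $e_{\e_k}(u_k)\wto\phi(\nu)\mu$, where $\mu$ is quantized and $\int P(\nu):\nabla X\di\mu=0$ for all $X\in C^1(\T;\R^N)$.
\end{theorem}

\subsection{Organization of the paper}
Section~\ref{sec:prel} collects notation and a priori estimates. Section~\ref{sec:size} bounds the size of the limit interfaces. Theorems~\ref{th:static}, \ref{th:main} and~\ref{th:stable} are proved in Sections~\ref{sec:static}, \ref{sec:flow} and~\ref{sec:stable}, respectively.

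\section{Preliminaries}\label{sec:prel}

\subsection{General notation}
Until Section~\ref{sec:stable} we assume \ref{K1}--\ref{K3}. We write $h=\e^2$, $t_n=nh$ and $\He=\He_\e$. We let $\Ro$ be the Fourier multiplier with symbol $\varrho(\e\xi)$, so that $\Ro^2=\He$. Objects on $\T$ are identified with periodic objects on $\R^N$. Integrals in $x$ are over $\T$, those in $y$ and $z$ are over $\R^N$, and $\|\cdot\|$ is the norm of $L^2(\T)$. For $\mathcal V$-valued maps, $\|u-u'\|_{L^1}$ is comparable to $\|u-u'\|^2$. We set $T:\nabla X=\sum T_{ij}\partial_jX_i$, and the divergence of a matrix is taken row by row. Constants may depend on $N$, $K$, $\mathcal V$, the energy bound and the test functions, but not on $\e$.

Let $\zeta$ be smooth. Expanding $\zeta$ in Fourier series and using~\ref{K2}, we get
\begin{equation}\label{eq:comm}
\|[\Ro,\zeta]v\|+\|[\e\nabla\Ro,\zeta]v\|\le C\e\|v\|,\qquad \|[\He,\zeta]v\|\le C\e\big(\|\Ro v\|+\e\|v\|\big).
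\end{equation}
For the second bound, note that $|\hat K(\xi+\e k)-\hat K(\xi)|\le C\e|k|(\varrho(\xi)+\e|k|)$. We also have $\|\He v\|+\|\e\nabla\He v\|\le C\|\Ro v\|$ by~\ref{K2}, and $|\zeta-\He\zeta|\le C\e^{1+\gamma}$ by~\ref{K1}.

\subsection{Measures with bounded divergence}
The two parts of the next statement are proved in~\cite{DR} and~\cite[Section~3]{ADHR}, respectively.

\begin{theorem}\label{th:cited}
Let $\omega$ be a finite non-negative measure on $\T$, and let $T\in L^1(\omega;\R^{N\times N})$ be such that $\dv(T\omega)$ is a finite measure.
\begin{enumerate}[label=(\roman*)]
\item If $\omega$ is singular with respect to the Lebesgue measure, then $\det T=0$ $\omega$-a.e.
\item If $\operatorname{rank}T\ge N-1$ $\omega$-a.e., then $\omega\ll\Ha$, and the restriction of $\omega$ to the points of positive upper $(N-1)$-density is $(N-1)$-rectifiable.
\end{enumerate}
\end{theorem}

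We also need a form of Allard's strong constancy lemma~\cite{Al}; see also~\cite{DDG}.

\begin{lemma}\label{le:const}
Let $B\subset\R^{N-1}$ be a ball, and let $m_k$ be bounded in $L^1(B)$ and converge in distributions to a constant $\theta$. Suppose that $\nabla m_k=\dv Y_k+g_k$, with $Y_k\to0$ in $L^1(B)$ and $g_k$ bounded in $L^1(B)$. Then $m_k\to\theta$ in measure.
\end{lemma}

\begin{proof}
For $\psi\in C_c^\infty(B)$, the functions $\psi m_k$ solve equations of the same type with compactly supported data, which we do not relabel. After a mollification changing $\psi m_k$ by $o(1)$ in $L^1$, all terms are smooth, and
\[
\psi m_k=\Delta^{-1}\dv\dv Y_k+\Delta^{-1}\dv g_k.
\]
The first term tends to $0$ in distributions and, by the weak-type Calder\'on--Zygmund estimate, in measure. The second is the convolution of $g_k$ with a locally integrable kernel, so it is precompact in $L^1_{\rm loc}$. Its only possible limit is $\psi\theta$.
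\end{proof}

\subsection{Difference quotients}
For $u\colon\T\to\mathcal V$ we set
\[
q_z(x)=\e^{-1}|u(x+\e z)-u(x)|^2,
\]
so that $e_\e(u)=\int q_zK(z)\di z$. We have $q_{-z}(x)=q_z(x-\e z)$ and, by the triangle inequality,
\begin{equation}\label{eq:tri}
q_{z+z'}(x)\le q_z(x)+q_{z'}(x+\e z).
\end{equation}
For $|z|\le1$, we average $q_z(x)\le q_y(x)+q_{y-z}(x+\e z)$ over $y\in B_1$, and we subdivide longer vectors. With $n=\lfloor|z|\rfloor+1$, this gives
\begin{equation}\label{eq:qe}
q_z(x)\le C\sum_{j=0}^ne_\e(u)(x+\e jz/n),\qquad \int q_z\di x\le C(1+|z|)\F_\e(u).
\end{equation}
Together with~\ref{K1}, this bound justifies dominated convergence in $z$, which we use without further mention. Translations by $O(\e)$ never affect weak$^\star$ limits.

Jensen's inequality and the identity $\|\e\nabla\Ro u\|^2=\frac\e2\iint q_z\,\Delta K$ yield
\begin{equation}\label{eq:L2}
\|u-\He u\|^2+\|\e\nabla\Ro u\|^2+\|\e\nabla\He u\|^2\le C\e\,\F_\e(u).
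\end{equation}
For a fixed $u\in BV(\T;\mathcal V)$, slicing gives $\int q_z\le\int|z\cdot\nu_u|\di\mu_u$ and $q_z\wto|z\cdot\nu_u|\mu_u$. In particular, $\F_\e(u^0)\le C$.

\subsection{The first variation}
For smooth $X$ we define
\begin{equation}\label{eq:fv}
\delta\F_\e(u;X)=\frac2\e\iint|u(x)-u(y)|^2\dv_x\big(X(x)K_\e(x-y)\big)\di y\di x .
\end{equation}
Symmetrizing in $x$ and $y$, we find that $\delta\F_\e(u;X)=\int T_\e:\nabla X\di x$, where
\begin{equation}\label{eq:T}
T_\e(x)=\int\Big(2K(z)\,q_z(x)\Id+\nabla K(z)\otimes z\int_0^1q_z(x-s\e z)\di s\Big)\di z .
\end{equation}
Let $\Phi_s=\mathrm{id}+sX$. For $\zeta$ smooth, $u,u'$ with values in $\mathcal V$ and $s$ small, a change of variables gives
\begin{equation}\label{eq:b}
\begin{split}
b(s)&:=\frac2\e\int\zeta(x)\,\He\big(|u(\Phi_s^{-1}(x))-u'|^2\big)(x)\di x\\
&\phantom{:}=\frac2\e\iint|u(x)-u'(x+\e z)|^2\,\zeta(\Phi_s)\det\nabla\Phi_s\;K\Big(z-\frac s\e X(x)\Big)\di z\di x .
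\end{split}
\end{equation}
Note that $\He(|v-u'|^2)-|v-\He u'|^2$ does not depend on $v\in\mathcal V$.

\begin{lemma}\label{le:EL}
Let $u$ be obtained from $u'$ by one step of~\eqref{eq:scheme}, with $\F_\e(u)\le C$. Set $w=u-u'$ and $D=2\e^{-3}\|\Ro w\|^2$. Then
\begin{equation}\label{eq:EL}
\delta\F_\e(u;X)=-\frac4\e\int u\cdot\dv(\He w\otimes X)\di x .
\end{equation}
Moreover, $\dv(T_\e-p\Id)=f$, with $\|p\|_{L^1}\le C\e\sqrt D$ and $\|f\|_{L^1}\le C\sqrt D$.
\end{lemma}

\begin{proof}
For $\zeta=1$, the function~\eqref{eq:b} is minimal at $s=0$. Hence~\eqref{eq:fv} vanishes if $u(y)$ is replaced by $u'(y)$. We subtract the two expressions. Terms independent of $x$ integrate to zero, and~\eqref{eq:EL} follows. Its right-hand side equals
\[
-\frac4\e\int(u-\He u)\cdot\big(\He w\dv X+(X\cdot\nabla)\He w\big)+\frac4\e\int\He w\cdot(X\cdot\nabla)\He u ,
\]
so the last assertion follows from~\eqref{eq:L2}.
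\end{proof}

\subsection{Energy estimates}
Let $w^n=u^n-u^{n-1}$ and $D^n=2\e^{-3}\|\Ro w^n\|^2$. For smooth $\zeta$ we set
\[
E_\zeta(u)=\frac2\e\int\zeta\,u\cdot(u-\He u),\qquad A_\zeta(v,u)=\frac2\e\int\zeta\,(v\cdot\He u-u\cdot\He v).
\]
Then $E_\zeta(u)=\int\zeta e_\e(u)+O(\e^\gamma)$ and $E_1=\F_\e$. The form $A_\zeta$ is antisymmetric and, by~\eqref{eq:comm} and~\ref{K1},
\begin{equation}\label{eq:A}
|A_\zeta(v,u)|\le C\big(\|\Ro v\|+\e\|v\|\big)\|u\|,\qquad |A_\zeta(v,u)|\le C\|v\|_{L^1}\|u\|_{L^\infty}.
\end{equation}
Expanding the squares, we obtain
\begin{equation}\label{eq:step}
E_\zeta(u^n)-E_\zeta(u^{n-1})=G^n_\zeta-\frac2\e\int\zeta\,w^n\cdot\He w^n+A_\zeta(w^n,u^n),
\end{equation}
where
\[
G_\zeta^n=\frac2\e\int\zeta\big(|u^n-\He u^{n-1}|^2-|u^{n-1}-\He u^{n-1}|^2\big)
\]
is non-positive if $\zeta\ge0$. Taking $\zeta=1$ gives
\begin{equation}\label{eq:diss}
\sup_n\F_\e(u^n)+\sum_nhD^n\le C .
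\end{equation}
By the Cauchy--Schwarz inequality and~\eqref{eq:L2}, for $i<j$ we have
\begin{equation}\label{eq:time}
\|\Ro(u^j-u^i)\|^2\le\frac{(j-i)\e}2\sum_{i<n\le j}hD^n,\qquad \|u^j-u^i\|^2\le C\e+C\|\Ro(u^j-u^i)\|^2 .
\end{equation}
In particular, $\|w^n\|^2\le C\e$, and therefore
\begin{equation}\label{eq:w}
\|\Ro w^n\|+\e\|w^n\|\le C\e^{3/2}\big(1+\sqrt{D^n}\big).
\end{equation}
Finally, \eqref{eq:comm} gives
\begin{equation}\label{eq:ims}
\frac2\e\int\zeta\,w^n\cdot\He w^n=\frac2\e\int\zeta|\Ro w^n|^2+O\big(h\,\e^{-1/2}\|w^n\|\sqrt{D^n}\big).
\end{equation}

\begin{lemma}\label{le:comp}
Up to a subsequence, Theorem~\ref{th:main}\ref{i} holds, and $u(t)\in BV(\T;\mathcal V)$.
\end{lemma}

\begin{proof}
By~\eqref{eq:qe}, $\|u_\e(t)(\cdot+y)-u_\e(t)\|_{L^1}\le C(|y|+\e)$. We split $[t,t']$ into $\lceil\sqrt{t'-t}/\e\rceil$ equal intervals and apply~\eqref{eq:time} to each of them. This gives $\|u_\e(t')-u_\e(t)\|_{L^1}\le C(\sqrt{t'-t}+\e)$. The assertions on $u$ follow from the Fr\'echet--Kolmogorov and Arzel\`a--Ascoli arguments.

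Now let $0<j-i\le\lceil1/\e\rceil$ and $\Lambda=\e+\sum_{i<n\le j}hD^n$. For $i<n\le j$ we have $\|u^n-u^i\|^2\le C\Lambda$. Hence, by~\eqref{eq:A} and~\eqref{eq:w},
\[
\sum_{i<n\le j}A_\zeta(w^n,u^n)=A_\zeta(u^j-u^i,u^i)+\sum_{i<n\le j}A_\zeta(w^n,u^n-u^i)\le C\Lambda .
\]
Let $\zeta\ge0$ and $\Lambda_\e(t)=t+\sum_{t_n\le t}hD^n$. By~\eqref{eq:step} and~\eqref{eq:ims}, the function $E_\zeta(u_\e(t))-C\Lambda_\e(t)$ is within $C\e$ of a non-increasing function. We conclude by applying Helly's theorem to $\Lambda_\e$ and to these functions, for a countable dense set of $\zeta\ge0$.
\end{proof}

\section{Size of the limit interfaces}\label{sec:size}

In this section we only use~\ref{K1}, the scheme~\eqref{eq:scheme} and the bound $\F_\e(u^n)\le C$. For $n\ge1$, let $\Gamma^n$ be the closed set of points near which $u^n$ is not constant. We define
\[
\lambda^n(U)=\e^{-1}\,|U\cap\{\dist(\cdot,\Gamma^n)<\e\}| .
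\]
If $x\in\Gamma^n$, then $\He u^{n-1}(x)$ has two nearest points in $\mathcal V$. Since $\He u^{n-1}$ is $C/\e$-Lipschitz, we get $|\He u^{n-1}-u^{n-1}|\ge c$ on $B_{c\e}(x)$. By~\eqref{eq:L2} and a covering argument,
\begin{equation}\label{eq:lambda}
\lambda^n(\T)\le C .
\end{equation}

Let $v\in\mathcal V$ and $\pi=\He\mathbf 1_{\{u^{n-1}=v\}}(x)$. For $v'\ne v$, the triangle inequality gives
\[
\He\big(|v'-u^{n-1}|^2-|v-u^{n-1}|^2\big)(x)\ge\sigma(v,v')(2\pi-1).
\]
Thus $u^n(x)=v$ whenever $\pi>1/2$. Letting $F^n$ be the closure of $\{u^n\ne v\}$, we infer that
\begin{equation}\label{eq:major}
\He\mathbf 1_{F^{n-1}}\ge\tfrac12\quad\text{on }F^n .
\end{equation}

\begin{lemma}\label{le:balls}
There is $C_0$ such that the following hold whenever $\int_FK\ge1/2$.
\begin{enumerate}[label=(\roman*)]
\item If $\rho\ge C_0$ and $|y|\le\rho-C_0/\rho$, then $F$ meets $B_\rho(y)$.
\item Let $y,y'\ne0$ and $\vartheta=\big|\frac y{|y|}-\frac{y'}{|y'|}\big|$. Suppose that $F$ is disjoint from $B_\rho(y)\cup B_{\rho'}(y')$, where $\rho,\rho'\ge1/\delta$, $|y|\le\rho+\delta$ and $|y'|\le\rho'+\delta+\vartheta$. Then $\vartheta\le C\delta$.
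\end{enumerate}
\end{lemma}

\begin{proof}
We measure sets by $K\di z$. Let $\mathbf n$ be a unit vector, $|s|\le3$ and $\rho\ge1$. Points of $\{z\cdot\mathbf n>s\}\setminus B_\rho((\rho+s)\mathbf n)$ satisfy $0<z\cdot\mathbf n-s\le|z-s\mathbf n|^2/(2\rho)$. So this set has measure at most
\begin{equation}\label{eq:cap}
C\int_0^\infty(1+l)^{-N-1-\gamma}\,l^{N-1}\,\frac l\rho\di l\le\frac C\rho .
\end{equation}

\textit{Proof of (i).} The ball $B_\rho(y)$ contains $B_{\rho/2}((\rho/2-C_0/\rho)\mathbf n)$, where $y=|y|\mathbf n$. The measure of the latter is at least $\frac12+(cC_0-C)/\rho$, which exceeds $\frac12$ if $C_0$ is large.

\textit{Proof of (ii).} We may assume $\delta\le1/C_0$. By~(i), $|y|\ge\rho-1$ and $|y'|\ge\rho'-1$. Let $\mathbf n=y/|y|$ and $\mathbf n'=y'/|y'|$. By~\eqref{eq:cap}, the two balls cover $\{z\cdot\mathbf n>0\}\cup\{z\cdot\mathbf n'>\vartheta\}$ up to a set of measure $C\delta$. The second half-space, but not the first, contains all points $l(\mathbf n'-\mathbf n)/\vartheta+z$ with $l\in[4,5]$, $z\perp\mathbf n'-\mathbf n$, $|z|\le1$ and $|z\cdot\mathbf n|<\vartheta$. These points form a set of measure at least $c\vartheta$. Hence $\frac12+c\vartheta-C\delta\le\frac12$.
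\end{proof}

\begin{lemma}\label{le:dens}
There is $\tau>0$ such that, if $x_0\in\Gamma^n$ and $\e^2\le r^2\le t_{n-1}$, then
\begin{equation}\label{eq:dens}
\sum_{0\le t_n-t_j\le r^2}h\,\lambda^j(B_r(x_0))\ge\tau r^{N+1}.
\end{equation}
\end{lemma}

\begin{proof}
We will choose $\kappa$ small, then $M$ and $L$ large, and finally $\tau$ small. If $r\le L\e$, the term $j=n$ alone gives~\eqref{eq:dens}. Let $r>L\e$. Arguing by induction, we suppose that the lemma holds with radius $\kappa r$ at all points and times, and that~\eqref{eq:dens} fails.

\smallskip
\textit{Step 1: there is a hole.} We pick $c\kappa^{-N}$ disjoint balls $B_{2\kappa r}(y)\subset B_{r/8}(x_0)$, and $c\kappa^{-2}$ times $t_j\in[t_n-r^2/2,t_n-r^2/4]$ at mutual distance larger than $\kappa^2r^2$. Suppose that every $B_{\kappa r}(y)$ meets every $\Gamma^j$. Then the left-hand side of~\eqref{eq:dens} is at least $c\kappa^{-N-2}\tau(\kappa r)^{N+1}$. This exceeds $\tau r^{N+1}$ if $\kappa=\kappa(N)$ is small, a contradiction. So there are $y_0\in B_{r/8}(x_0)$, one of these times $t_{n_0}$, and $v\in\mathcal V$, such that $u^{n_0}=v$ on $B_{\kappa r}(y_0)$.

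With $F^j$ as in~\eqref{eq:major}, let $\rho^j=\dist(\cdot,F^j)$, and let $a^j$ be the mean of $\rho^j$ on $B=B_{\kappa r/8}(y_0)$. Then $a^{n_0}\ge\frac78\kappa r$, and $|\rho^j-a^j|\le\kappa r/4$ on $B$.

\smallskip
\textit{Step 2: the hole grows when the interface is small.} Let $n_0<j\le n$ and suppose that $a^{j-1}\ge\kappa r/2$. By~\eqref{eq:major} and Lemma~\ref{le:balls}(i), rescaled by $\e$,
\begin{equation}\label{eq:loss}
\rho^j\ge\rho^{j-1}-C_1h/r\quad\text{on }B,\qquad C_1=4C_0/\kappa .
\end{equation}
Suppose in addition that $a^j\le r/2$. We set $M=2C_1+8$ and
\[
S=\{y\in B:\rho^j(y)\le\rho^{j-1}(y)+Mh/r\}.
\]
To each $y\in S$ we assign a nearest point of $F^j$, which we call its foot. All feet lie in $\Gamma^j\cap B_{3r/4}(x_0)$.

Let $y,y'\in S$ have feet $x,x'$ with $|x-x'|\le\e$. Let $\mathbf n,\mathbf n'$ be the directions of $y-x$ and $y'-x$, and let $\vartheta=|\mathbf n-\mathbf n'|$. Since $|y-x'|\ge|y-x|$, we have $\mathbf n\cdot(x'-x)\le Ch/r$. Therefore
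\[
|y'-x|\le|y'-x'|+\mathbf n'\cdot(x'-x)\le\rho^{j-1}(y')+Ch/r+\e\vartheta ,
\]
while $|y-x|\le\rho^{j-1}(y)+Mh/r$. By~\eqref{eq:major} at $x$ and Lemma~\ref{le:balls}(ii), we get $\vartheta\le C\e/r$. Thus the points of $S$ whose feet are within $\e$ of $x$ lie within $C\e$ of one line.

A maximal $\e$-separated set of feet has at most $C\e^{1-N}\lambda^j(B_r(x_0))$ elements. Hence $|S|\le Cr\lambda^j(B_r(x_0))$, with $C$ independent of $\tau$. We call $j$ \emph{good} if $\lambda^j(B_r(x_0))\le\sqrt\tau\,r^{N-1}$. For good $j$ and small $\tau$ we have $|S|\le|B|/2$, and~\eqref{eq:loss} then gives $a^j\ge a^{j-1}+4h/r$.

\smallskip
\textit{Step 3: conclusion.} The steps which are not good have total duration at most $\sqrt\tau\,r^2$. By~\eqref{eq:loss}, they decrease $a^j\wedge(r/2)$ by at most $C_1\sqrt\tau\,r\le\kappa r/4$ in total. Each good step increases this quantity by at least $4h/r$, or brings it to $r/2$. In particular, $a^j\ge\kappa r/2$ throughout.

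The good steps have total duration at least $r^2/8$, so the value $r/2$ is reached, and $a^n\ge r/2-\kappa r/4$. Then $\rho^n(y_0)>r/8$, so that $u^n=v$ near $x_0$. This contradicts $x_0\in\Gamma^n$.
\end{proof}

\begin{proposition}\label{pr:size}
If $e_\e(u_\e(t))\wto\omega_t$ for all $t$, then $\Ha(\supp\omega_t)<\infty$ for a.e.\ $t>0$.
\end{proposition}

\begin{proof}
Up to a subsequence, the sets $\bigcup_n\Gamma^n\times[t_n,t_{n+1}]$ converge in the Kuratowski sense to a closed set $\Gamma$, with time slices $\Gamma_t$. If $x\notin\Gamma_t$, then $u_\e(t)$ is eventually constant on a fixed ball around $x$, so $e_\e(u_\e(t))=O(\e^\gamma)$ near $x$. Hence $\supp\omega_t\subset\Gamma_t$.

Let $I\subset(0,\infty)$ be a compact interval and let $r$ be small. By~\eqref{eq:lambda}, Lemma~\ref{le:dens} and a packing argument, $\Gamma\cap(\T\times I)$ is covered by $C_Ir^{-N-1}$ cylinders of radius $r$ and duration $r^2$. So the least number $k_r(t)$ of balls of radius $r$ covering $\Gamma_t$ satisfies $\int_Ir^{N-1}k_r(t)\di t\le C_I$. We conclude by Fatou's lemma.
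\end{proof}

\section{Proof of Theorem \ref{th:static}}\label{sec:static}

The following result is used for both critical points and evolutions.

\begin{proposition}\label{pr:static}
Let $\e=\e_k\to0^+$, and let $u_k$ be as in Lemma~\ref{le:EL} with $D\le C$. Suppose that $e_\e(u_k)\wto\omega$ and $\Ha(\supp\omega)<\infty$. Then $\omega=\phi(\nu)\mu$ with $\mu$ quantized, and
\begin{equation}\label{eq:flat}
q_z\wto|z\cdot\nu|\,\mu\quad\text{for every }z\in\R^N .
\end{equation}
\end{proposition}

\begin{proof}
The conclusion determines $\mu$ and $\pm\nu$ in terms of $\omega$, so we may pass to subsequences freely.

\smallskip
\textit{Step 1: the limit gauges.} By~\eqref{eq:qe}, we may assume that $q_z(x)\di x\di z\wto d_x(z)\di\omega(x)\di z$, with $0\le d_x(z)\le C(1+|z|)$ and $\int d_xK=1$. We test~\eqref{eq:tri} against a countable family of functions, and do the same with the inequality
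\[
\iint q_{z-y}(x+\e y)\psi(y)\psi(z)\di y\di z\le0\qquad\Big(\psi\in C_c(\R^N),\ \textstyle\int\psi=0\Big).
\]
It follows that, for $\omega$-a.e.\ $x$, the function $d=d_x$ is even, subadditive almost everywhere, and conditionally negative definite in the integral sense.

Let $g_l$ be the heat kernel at time $l$. By the L\'evy--Khintchine formula and the linear growth, $d*g_l$ has the form~\eqref{eq:gauge}, with $c=d*g_l(0)\ge0$ and some measure $\mathfrak m_l$. By uniqueness, $\mathfrak m_l=e^{-l|\xi|^2}\mathfrak m$ for a single measure $\mathfrak m$. Letting $l\to0$, we see that $d$ agrees a.e.\ with a function of the form~\eqref{eq:gauge}. This function is continuous, hence a gauge.

\smallskip
\textit{Step 2: rectifiability.} By~\eqref{eq:T}, $T_\e\wto\mathcal T(d_x)\omega$. By Lemma~\ref{le:EL}, the divergence of this limit is a finite measure. Since $\omega$ is singular, Theorem~\ref{th:cited}(i) and~\ref{K3} give $d_x(z)=|z\cdot\nu(x)|/\phi(\nu(x))$ for some unit vector $\nu(x)$. We set $\mu=\omega/\phi(\nu)$, so that $\mathcal T(d_x)\omega=P(\nu)\mu$ by~\eqref{eq:Tflat}.

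The kernel of $P(\nu)$ is $\R\nu$. Moreover, $\mu$ has positive upper density $\mu$-a.e., because $\Ha(\supp\mu)<\infty$. By Theorem~\ref{th:cited}(ii), $\mu=\theta\Ha\mres\Sigma$ with $\Sigma$ rectifiable. At $\mu$-a.e.\ point, the blow-up of $P(\nu)\mu$ is divergence-free and equals a constant matrix times the area measure of the tangent plane. Hence $\nu$ is normal to $\Sigma$.

To obtain~\eqref{eq:flat} for a given $z$, we average the bound $|q_{z+y}(x)-q_z(x)|\le q_y(x+\e z)$ over $y\in B_r$. We then let $k\to\infty$ and afterwards $r\to0$.

\smallskip
\textit{Step 3: blow-up.} It remains to show that $\theta\in\Theta$. With $f$ as in Lemma~\ref{le:EL}, we may assume that $|f|\di x\wto\mathsf f$. We fix a Lebesgue point $x_0$ of $\nu\otimes\nu$ at which $\mu$ has the tangent plane $\nu^\perp$, with density $\theta$, and $\mathsf f(B_r(x_0))=O(r^{N-1})$. These conditions hold $\mu$-a.e. We choose coordinates $x=(x',x_N)$ with $\nu(x_0)=\mathrm e_N$.

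We replace $u_k$ by $u_k(x_0+r\,\cdot)$ and $\e$ by $\e/r$, keeping the same notation. All limits below are taken first as $k\to\infty$ and then as $r\to0$. Thus $p,f\to0$ in $L^1_{\rm loc}$, and
\[
q_z\wto\theta|z_N|\,\Ha\mres\{x_N=0\}.
\]
In particular, $q_z\to0$ in $L^1_{\rm loc}$ away from $\{x_N=0\}$, and everywhere if $z_N=0$.

Let $B$ be the unit ball of $\R^{N-1}$. We write $\langle g\rangle=\int_{-1}^1g\di x_N$, and we write $\approx$ for equality up to terms vanishing in $L^1(B)$. We set $m_a=\langle q_{a\mathrm e_N}\rangle$ and $m=m_1$. Applying~\eqref{eq:tri} with horizontal increments, we get
\[
\langle q_z(\cdot-s\e z)\rangle\approx m_{z_N}\approx m_{|z_N|}\qquad(0\le s\le1).
\]
For $a,b>0$, the function
\[
\big\langle q_{a\mathrm e_N}+q_{b\mathrm e_N}(\cdot+\e a\mathrm e_N)-q_{(a+b)\mathrm e_N}\big\rangle
\]
is non-negative, and its integral over $B$ tends to zero. Hence $m_{a+b}\approx m_a+m_b$. This gives $m_a\approx|a|m$ for rational $a$, and then for all $a$ by~\eqref{eq:tri}. From~\eqref{eq:T} and~\eqref{eq:Tflat} we infer that
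\[
\langle(T_\e)_{ij}\rangle\approx m\,P(\mathrm e_N)_{ij}=\phi(\mathrm e_N)\,m\,\delta_{ij}\qquad(i,j<N).
\]

We now integrate the first $N-1$ equations of $\dv(T_\e-p\Id)=f$ against a cut-off in $x_N$. This yields $\nabla m=\dv Y+g$ with $Y\approx0$ and $g\approx0$. Along a suitable diagonal sequence, Lemma~\ref{le:const} gives $m\to\theta$ in measure.

\smallskip
\textit{Step 4: counting the sheets.} For $s\in\R$, let $\ell(x',s)$ be the sum of the values of $\sigma$ between consecutive points of a vertical grid:
\[
\ell(x',s)=\sum_{j\in\mathbb Z:\ \e|s+j|<1}\e\,q_{\mathrm e_N}\big(x',\e(s+j)\big)\in\Theta .
\]
This function is $1$-periodic in $s$, with mean $m(x')$. For $b\in(0,1)$, let $\ell_b(x',s)$ be the corresponding sum after the points $\e(s+j+b)$ are inserted. The triangle inequality gives $\ell_b\ge\ell$, while the mean of $\ell_b$ is $\approx m_b+m_{1-b}\approx m$. Hence $\ell_b-\ell\to0$ in $L^1(B\times(0,1))$.

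The sums $\ell_b(x',s)$ and $\ell_{1-b}(x',s+b)$ use the same grid. They differ only by terms located near $x_N=\pm1$, which vanish in $L^1$. So $\ell(x',s+b)-\ell(x',s)\to0$ in $L^1$. Integrating in $b$, we get $\ell-m\to0$ in $L^1$, and therefore $\dist(m,\Theta)\approx0$. Since $\Theta$ is closed, Step~3 gives $\theta\in\Theta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:static}]
Let $e_{\e_k}(u_k)\wto\omega$ along a subsequence. Proposition~\ref{pr:size}, applied to the constant evolutions, gives $\Ha(\supp\omega)<\infty$. Proposition~\ref{pr:static} then applies with $D=0$. Since $\dv T_\e=0$, we also get $\dv(P(\nu)\mu)=0$.
\end{proof}

\section{Proof of Theorem \ref{th:main}}\label{sec:flow}

We work along the subsequence of Lemma~\ref{le:comp}. We set $u_\e(t)=u^0$ and $\mu_t=\mu_{u^0}$ for $t\le0$.

\subsection{Structure at fixed times}
Let $D_\e(t)=D^n$ on $[t_n,t_{n+1})$. By~\eqref{eq:diss}, Fatou's lemma and Proposition~\ref{pr:size}, for a.e.\ $t>0$ we have $\liminf D_\e(t)<\infty$ and $\Ha(\supp\omega_t)<\infty$. By Proposition~\ref{pr:static}, $\omega_t=\phi(\nu)\mu_t$ with $\mu_t$ quantized. Moreover, \eqref{eq:flat} holds along every subsequence on which $D_\e(t)$ is bounded. Since $|\{D_\e>M\}|\le C/M$ for all $M$, dominated convergence gives
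\begin{equation}\label{eq:flat2}
q_z\di x\di t\wto|z\cdot\nu|\,\bar\mu\quad\text{for every }z,\qquad\text{where }\bar\mu=\mu_t\di t .
\end{equation}

By~\eqref{eq:tri},
\begin{equation}\label{eq:chain}
\frac{|u_\e(x+k\e z,t)-u_\e(x,t)|^2}{k\e}\le\frac1k\sum_{j<k}q_z(x+j\e z,t).
\end{equation}
We let $\e\to0$ with $k\e\to l$, and then $l\to0$. For a.e.\ $t$ and all $z$, this gives $|z\cdot\nu_{u(t)}|\mu_{u(t)}\le|z\cdot\nu|\mu_t$. Hence $\mu_{u(t)}\le\mu_t$, and $\nu_{u(t)}=\pm\nu$ a.e.\ on $J_{u(t)}$. This proves~\ref{ii}.

\subsection{The velocity}
For $s\in(0,1]$, we set
\[
w_s(t)=u_\e(t+\e s)-u_\e(t),\qquad q_{z,s}(x,t)=\e^{-1}|u_\e(x+\e z,t+\e s)-u_\e(x,t)|^2 .
\]
By~\eqref{eq:diss} and~\eqref{eq:time}, $q_{z,s}$ is locally bounded in $L^1$, and
\begin{equation}\label{eq:second}
\int_\R\iint K\big(2q_{z,s}(t)-q_z(t)-q_z(t+\e s)\big)\di z\di x\di t=\frac2\e\int_\R\|\Ro w_s(t)\|^2\di t\le Cs(s+\e).
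\end{equation}
The identity behind~\eqref{eq:second} holds at each time, so the bound persists with a cut-off in $t$. For fixed $s$, the triangle inequality and~\eqref{eq:flat2} allow us to extract a subsequence along which $q_{z,s}\wto Q_{z,s}$ for all $z$.

\begin{lemma}\label{le:vel}
Any such limit has the form $Q_{z,s}=(|z\cdot\nu|+s\psi_s(z))\bar\mu$, for some functions $\psi_s(z)$ of $(x,t)$. Set $W_s=\psi_s(0)$. There is a function $V_s$ such that $|\psi_s(z)|\le W_s$, $|V_s|\le W_s$, and
\[
\iint K(z)\,\big|\psi_s(z)+V_s\sgn(z\cdot\nu)\big|\di z\di\bar\mu\le Cs,\qquad \int\min\{W_s^2,W_s/s\}\di\bar\mu\le C .
\]
\end{lemma}

\begin{proof}
The triangle inequality and~\eqref{eq:flat2} give
\begin{equation}\label{eq:Q}
|Q_{z,s}-Q_{z',s}|\le|(z-z')\cdot\nu|\,\bar\mu\le Q_{z,s}+Q_{z',s}.
\end{equation}
Hence $Q_{z,s}=(|z\cdot\nu|+s\psi_s(z))\bar\mu+S_s$, where $S_s\ge0$ is singular with respect to $\bar\mu$ and independent of $z$. The function $\psi_s$ can be chosen Lipschitz in $z$, and $|\psi_s(z)|\le W_s$.

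By the second inequality in~\eqref{eq:Q}, $\psi_s(z)+\psi_s(z')\ge0$ whenever $z\cdot\nu>0>z'\cdot\nu$. We set $V_s=-\inf_{z\cdot\nu>0}\psi_s(z)$. Then $\psi_s(z)+V_s\sgn(z\cdot\nu)\ge0$ for a.e.\ $z$, and its integral against $K$ is $g_s=\int K\psi_s\di z$. By~\eqref{eq:second},
\[
s\int g_s\di\bar\mu+S_s(\T\times\R)\le Cs^2 .
\]
Along a further subsequence, the triangle inequality in time gives $Q_{0,s}\le kQ_{0,s/k}$ for all $k\in\mathbb N$. So the mass of $S_s$ is at most $Cs^2/k$, that is, $S_s=0$. The first estimate follows.

For the second, \eqref{eq:Q} gives $\psi_s(z)\ge W_s-2|z\cdot\nu|/s$. Since $\psi_s(z)+\psi_s(-z)\ge0$ for all $z$, we may restrict the integral defining $g_s$ to the slab $|z\cdot\nu|\le sW_s/4$. We obtain $g_s\ge cW_s\min\{1,sW_s\}$.
\end{proof}

We fix a subsequence along which the limits exist for all $s=1/j$. By Lemma~\ref{le:vel}, the functions $V_s$ and $W_s$ are locally equi-integrable. Along a subsequence of $s=1/j\to0$, we thus have $V_s\rightharpoonup V$ in $L^1_{\rm loc}(\bar\mu)$, with $V\in L^2(\bar\mu)$ and $V=0$ for $t<0$. Moreover, for every $\Psi\in L^1(\R^N)$,
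\begin{equation}\label{eq:limpsi}
\int\Psi(z)\,\psi_s(z)\di z\rightharpoonup-V\int\Psi(z)\sgn(z\cdot\nu)\di z\quad\text{in }L^1_{\rm loc}(\bar\mu).
\end{equation}
Indeed, it suffices to write $|\Psi|\le MK+(|\Psi|-MK)_+$, apply Lemma~\ref{le:vel}, and let $M\to\infty$.

The next lemma compares single steps with increments over times of order $\e$.

\begin{lemma}\label{le:meso}
For every $\bar t>0$, we have $\sum_{t_n\le\bar t}h\,\e^{-1}\|w^n\|^2\to0$. Moreover, let $A_t$ be bilinear forms, depending on $\e$ and vanishing for $t\ge\bar t$, such that $A_t$ and $\partial_tA_t$ satisfy the first bound in~\eqref{eq:A}. Then
\[
\limsup_{\e\to0}\Big|\sum_{n\ge1}A_{t_n}(w^n,u^n)-\frac1{\e s}\int_\R A_t(w_s(t),u_\e(t))\di t\Big|\le C\sqrt s .
\]
\end{lemma}

\begin{proof}
Lemma~\ref{le:vel} applies to every subsequential limit. Hence, for every $s'\in(0,1]$ and every bounded interval $I$, we have $\limsup\int_I\e^{-1}\|w_{s'}(t)\|^2\di t\le C_Is'$. Let $\bar u^n$ be the mean of $u_\e$ over $(t_n-\e s,t_n)$. For $t\in[t_n,t_{n+1})$,
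\[
\|u^n-\bar u^n\|\le\frac1s\int_0^s\|w_{s'}(t-\e s')\|\di s'+\frac{C\e}s .
\]
Therefore
\begin{equation}\label{eq:ubar}
\limsup_{\e\to0}\sum_{t_n\le\bar t}h\,\e^{-1}\|u^n-\bar u^n\|^2\le Cs .
\end{equation}
Since $\|\bar u^n-\bar u^{n-1}\|\le C\e/s$ and $s$ is arbitrary, the first claim follows.

Next, $w_s(t)$ is the sum of the $w^n$ with $t<t_n\le t+\e s$. By~\eqref{eq:w} and~\eqref{eq:diss},
\[
\frac1{\e s}\int_\R A_t(w_s(t),u_\e(t))\di t=\sum_nA_{t_n}(w^n,\bar u^n)+O(\sqrt\e).
\]
The second claim follows from~\eqref{eq:w}, \eqref{eq:ubar} and the Cauchy--Schwarz inequality.
\end{proof}

\subsection{The motion law}
We can now prove the remaining assertions. When passing to the limit, we use the bound $|q_{z,s}-q_z|\le q_{0,s}(\cdot+\e z)$ for dominated convergence in $z$.

\begin{proof}[Proof of \ref{iii}]
Let $X\in C_c^\infty(\T\times(0,\infty);\R^N)$. The forms
\[
A_t(v,u)=-4\e\int u\cdot\dv(\He v\otimes X(t))
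\]
are admissible in Lemma~\ref{le:meso}. By~\eqref{eq:EL}, $A_{t_n}(w^n,u^n)=h\,\delta\F_\e(u^n;X(t_n))$. By~\eqref{eq:T} and~\eqref{eq:flat2}, the sum of these terms converges to $\int P(\nu):\nabla X\di\bar\mu$. On the other hand, expanding the squares as in Lemma~\ref{le:EL}, we have
\[
\frac1{\e s}A_t(w_s,u_\e)=\frac2s\iint(q_{z,s}-q_z)\,(\e K\dv X-X\cdot\nabla K)\di z\di x .
\]
We let $\e\to0$ and then $s\to0$, using~\eqref{eq:limpsi}. Since $\int\sgn(z\cdot\nu)\nabla K\di z=-\frac12\beta(\nu)\nu$, we obtain
\begin{equation}\label{eq:force}
\int P(\nu):\nabla X\di\bar\mu=-\int\beta(\nu)V\nu\cdot X\di\bar\mu .
\end{equation}
Localizing in time gives~\ref{iii}.
\end{proof}

\begin{proof}[Proof of \ref{iv}]
Let $\zeta\ge0$ and $X$ be smooth and compactly supported in $\T\times\R$.

\smallskip
\textit{Step 1: the flux.} We have
\[
A_\zeta(w_s,u_\e)=-\iint\big(\zeta(x+\e z)-\zeta(x)\big)K\,(q_{z,s}-q_z)+\frac1\e\int(\zeta-\He\zeta)\big(|u_\e+w_s|^2-|u_\e|^2\big).
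\]
The time integral of the last term is $O(\e^{1+\gamma})$. Lemma~\ref{le:meso}, \eqref{eq:limpsi} and the identity $\int z\sgn(z\cdot\nu)K\di z=\nabla\phi(\nu)$ give
\begin{equation}\label{eq:flux}
\sum_{n\ge1}A_{\zeta(t_n)}(w^n,u^n)\to\int V\,\nabla\phi(\nu)\cdot\nabla\zeta\di\bar\mu .
\end{equation}

\textit{Step 2: the dissipation.} We evaluate $\zeta$ and $X$ at time $t_n$, and we set
\[
\mathcal M(u)=\delta\F_\e(u;\zeta X)+\iint\zeta\,q_z\,\nabla^2K(z):X\otimes X\di z\di x .
\]
We show that each of the first two terms on the right-hand side of~\eqref{eq:step} is at most $h\mathcal M$, up to errors.

Take $u=u'=u^{n-1}$ in~\eqref{eq:b}. The pointwise minimality of $u^n$ gives $G^n_\zeta\le b(h)-b(0)$. We have $b'(0)=\delta\F_\e(u^{n-1};\zeta X)$. By~\ref{K1}, for $0\le s\le h$ we also have
\[
h\,b''(s)=2\iint\zeta\,q_z\,\nabla^2K:X\otimes X+O(\e).
\]
Hence
\begin{equation}\label{eq:d1}
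G^n_\zeta\le h\mathcal M(u^{n-1})+Ch\e .
\end{equation}

Next, completing the square gives
\[
-\frac2\e\int\zeta|\Ro w^n|^2\le h\Big(\frac4\e\int\zeta\,\Ro w^n\cdot(X\cdot\nabla)\Ro u^n+2\e\int\zeta\,|(X\cdot\nabla)\Ro u^n|^2\Big).
\]
By~\eqref{eq:comm}, $a\nabla\Ro u^n-\nabla\Ro(au^n)$ is bounded in $L^2$ for every smooth $a$. In view of~\eqref{eq:EL}, the first term in parentheses therefore equals $\delta\F_\e(u^n;\zeta X)+O(\sqrt{\e D^n})$. Let $a_{ij}=\zeta X_iX_j$. By~\eqref{eq:L2}, the second term equals, up to $O(\sqrt\e)$,
\[
-2\e\sum_{i,j}\int a_{ij}\,u^n\cdot\partial_{ij}\He u^n=\sum_{i,j}\Big(\iint a_{ij}\,q_z\,\partial_{ij}K-\e\int|u^n|^2\,\He\partial_{ij}a_{ij}\Big).
\]
Together with~\eqref{eq:ims}, this shows that
\begin{equation}\label{eq:d2}
-\frac2\e\int\zeta\,w^n\cdot\He w^n\le h\mathcal M(u^n)+Ch\big(\sqrt\e+\e^{-1/2}\|w^n\|\big)\big(1+\sqrt{D^n}\big).
\end{equation}

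\textit{Step 3: the limit.} We insert~\eqref{eq:d1} and~\eqref{eq:d2} into~\eqref{eq:step} and sum over $n\ge1$. The left-hand side sums to
\[
-E_{\zeta(0)}(u^0)-\int_0^\infty E_{\partial_t\zeta}(u_\e(t))\di t.
\]
The errors vanish in the limit, by~\eqref{eq:diss} and Lemma~\ref{le:meso}. We use~\eqref{eq:flat2}, \eqref{eq:force}, \eqref{eq:flux} and the identity $\int|z\cdot\nu|\nabla^2K\di z=\frac12\beta(\nu)\,\nu\otimes\nu$. This gives
\[
-\int\zeta(\cdot,0)\di\omega_0\le\int_{t>0}\Big(\phi\,\partial_t\zeta+V\nabla\phi\cdot\nabla\zeta+\zeta\beta\big((X\cdot\nu)^2-2VX\cdot\nu\big)\Big)\di\bar\mu .
\]
We conclude by letting $X\to V\nu$ in $L^2(\bar\mu)$.
\end{proof}

\begin{proof}[Proof of \ref{v}]
The argument in~\eqref{eq:chain}, applied in the time direction, gives $|\partial_t\chi|\le CQ_{0,1}\ll\bar\mu$. Together with~\ref{ii}, this shows that $\chi$ is locally $BV$ in space-time, with $|D\chi|\ll\bar\mu$.

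Let $Y=(V\nabla\phi(\nu),\phi(\nu))$. By~\ref{iv}, the space-time divergence of $Y\bar\mu$ is non-positive in $\T\times(0,\infty)$, so it is a Radon measure. Let $g$ be a $C^1$ function, and let $\eta\in C^1_c(\R)$ satisfy $\eta'(0)=1$. We test this measure with $l\psi\,\eta(g/l)$, where $\psi\in C_c^1$, and we let $l\to0$. We obtain $Y\cdot\nabla_{x,t}g=0$ $\bar\mu$-a.e.\ on $\{g=0\}$.

By De Giorgi's structure theorem, $|D\chi|$ is concentrated on countably many $C^1$ hypersurfaces, to which $D\chi$ is normal. Hence $\phi(\nu)\partial_t\chi+V\nabla\phi(\nu)\cdot D_x\chi=0$. Finally, $D_x\chi$ is parallel to $\nu$ and $\nabla\phi(\nu)\cdot\nu=\phi(\nu)$, which gives~\ref{v}.
\end{proof}

\section{Application to heat kernels}\label{sec:stable}

\begin{proof}[Proof of Theorem~\ref{th:stable}]
The function $\varphi$ in~\eqref{eq:stable} is a strictly convex norm, smooth away from the origin.

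\smallskip
\textit{Proof of \ref{K1} and \ref{K2}.} Condition~\ref{K2} holds with $\varrho=e^{-\varphi^\alpha/2}$. The kernel $K$ is the density of a symmetric stable law, and it is smooth with bounded derivatives. It is positive on some ball $B_r$. By stability, $K$ is the $n$-fold convolution of $K_{n^{-1/\alpha}}$, so it is positive on the ball of radius $n^{1-1/\alpha}r$ for every $n$. Hence $K>0$.

We recall a standard consequence of dyadic decomposition. If $\lambda>0$ and $|\nabla^kg(\xi)|\le C_k|\xi|^{\lambda-k}$ for all $k$, then the inverse Fourier transform of $g$ is $O(|z|^{-N-\lambda})$ away from the origin. We apply this to $\hat K-1$ multiplied by monomials of degree $j$. We obtain $|\nabla^jK(z)|\le C|z|^{-N-\alpha-j}$, and~\ref{K1} follows.

\smallskip
\textit{Proof of \ref{K3}.} Let $d$ be as in~\eqref{eq:gauge}, with $\mathcal T(d)\nu=0$. We rescale so that $\varphi(\nu)=1$, and we set $\nu^*=\nabla\varphi(\nu)$. By convexity,
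\begin{equation}\label{eq:dual}
\nu^*\cdot\nu=1,\qquad |\xi\cdot\nu^*|\le\varphi(\xi),\qquad |\nu\cdot\nabla\varphi(\xi)|\le1 .
\end{equation}
Let $\Psi=2K+(z\cdot\nu)\,\nu^*\cdot\nabla K$, so that $\hat\Psi=\hat K-(\xi\cdot\nu^*)\,\nu\cdot\nabla\hat K$. Then
\begin{equation}\label{eq:L}
0=\nu^*\cdot\mathcal T(d)\nu=\int d\,\Psi\di z=c+\int(1-\hat\Psi)\di\mathfrak m .
\end{equation}

For $0\le t\le r$, we set $f_t(r)=e^{-r^\alpha}(1+\alpha tr^{\alpha-1})$. Since $\alpha\le2$,
\[
f_t'(r)=-\alpha e^{-r^\alpha}r^{\alpha-2}\big(r+\alpha tr^\alpha-(\alpha-1)t\big)<0\qquad\text{for }r>t.
\]
With $t=|\xi\cdot\nu^*|$, we deduce from~\eqref{eq:dual} that
\begin{equation}\label{eq:symb}
\hat\Psi(\xi)\le f_t(\varphi(\xi))\le f_t(t).
\end{equation}
By strict convexity, the second inequality is strict unless $\xi\in\R\nu$.

Let $k$ be the density on $\R$ with $\hat k(t)=e^{-|t|^\alpha}$. It is a mixture of centered Gaussians, so $k'<0$ on $(0,\infty)$. The Fourier transform of $2k(l)+lk'(l)$ is $f_{|t|}(|t|)$. Hence~\eqref{eq:L} and~\eqref{eq:symb} give
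\[
\begin{split}
0&\ge\int_\R d(l\nu^*)\big(2k(l)+lk'(l)\big)\di l\\
&=2\int_0^\infty\!\!\int_0^\infty|k'(l+l')|\,\Big(d(l\nu^*)+d(l'\nu^*)-d((l+l')\nu^*)\Big)\di l\di l' .
\end{split}
\]
The last integrand is non-negative by subadditivity, so equality holds throughout. Equality in~\eqref{eq:symb} forces $\mathfrak m$ to be concentrated on $\R\nu$, so $d$ depends only on $z\cdot\nu$. Equality in the last display shows that the continuous function $l\mapsto d(l\nu^*)$ is additive on $(0,\infty)$. Thus $d$ is a multiple of $|z\cdot\nu|$.

\smallskip
\textit{The limit coefficients.} Under $K\di z$, the variable $z\cdot\nu/\varphi(\nu)$ has density $k$. The formulas for $\phi$ and $\beta$ follow from $\int|l|k(l)\di l=\frac2\pi\Gamma(1-\frac1\alpha)$ and $k(0)=\frac1\pi\Gamma(1+\frac1\alpha)$.

\smallskip
\textit{Prescribing the anisotropy.} Let $\psi(\xi)=\int_{\mathbb S^{N-1}}|\xi\cdot y|\,b(y)\di\Ha(y)$, and let $\alpha\in(0,2)$. Away from the origin, the inverse Fourier transform of $-\psi^\alpha$ has the form $b_\alpha(z/|z|)|z|^{-N-\alpha}$, with $b_\alpha$ smooth and even. By dyadic decomposition, $b_\alpha$ depends continuously on $\alpha$ in the uniform norm. For some $c_\alpha>0$ we have
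\[
\psi(\xi)^\alpha=\int(1-\cos(\xi\cdot z))\,\frac{b_\alpha(z/|z|)}{|z|^{N+\alpha}}\di z=c_\alpha\int_{\mathbb S^{N-1}}|\xi\cdot y|^\alpha\,b_\alpha(y)\di\Ha(y).
\]
Indeed, the difference of the first two expressions is a polynomial which is even and $\alpha$-homogeneous, hence zero. Since $c_1b_1=b>0$, we have $b_\alpha>0$ for $\alpha>1$ close to $1$. For such $\alpha$, a suitable multiple $\varphi$ of $\psi$ has the form~\eqref{eq:stable} and gives $\phi=\psi$.
\end{proof}

\end{document}
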